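\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Vs}{\operatorname{Vol}_{s}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aff}{Aff}

\title{The Yamabe invariant of 3-manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 53C23, 55R10, 57K30, 57R65}
\keywords{Yamabe invariant, scalar curvature, fiber bundle, reducible 3-manifold, surgery}

\begin{document}

\begin{abstract}
We show that the minimal volume under a lower scalar curvature bound is submultiplicative for all smooth oriented bundles of closed 3-manifolds, over closed bases of any dimension and with any monodromy. In particular, the Yamabe invariant of the total space is non-negative as soon as that of the fiber or that of the base is. The main difficulty comes from reducible fibers, whose prime summands can be mixed by the monodromy. We separate the summands by extending the bundle to a bundle of 4-dimensional compression bodies, which we construct from flat conformal structures and their hyperbolic fillings. Combined with a recent proof of Gromov's scalar curvature bound for the simplicial volume, our result shows that one and three are the only fiber dimensions in which submultiplicativity always holds.
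\end{abstract}

\maketitle

\section{Introduction}

The Yamabe invariant of a closed connected smooth manifold $X$ of dimension $n\geq2$ was defined by Kobayashi~\cite{Ko} and Schoen~\cite{Sch} as
\[
\sigma(X):=\sup_{\mathcal C}\ \inf_{g\in\mathcal C}\ \frac{\int_X\scal_g\,d\vol_g}{\vol(X,g)^{(n-2)/n}},
\]
where $\mathcal C$ runs over all conformal classes. It is positive exactly when $X$ has a metric of positive scalar curvature. Its negative part is a minimal volume: if we set
\[
\Vs(X):=\inf\{\vol(X,g)\mid \scal_g\geq -n\},
\]
then $\Vs(X)=(\max\{-\sigma(X),0\}/n)^{n/2}$. The definition of $\Vs$ also applies to disconnected manifolds, where it is additive, and to the circle, where it gives zero.

Even the sign of $\sigma$ is difficult to determine. It is known for 3-manifolds by Perelman's work~\cite{An,KL} and for K\"ahler surfaces~\cite{LeB}. Moreover, $\sigma\geq0$ for simply connected manifolds of dimension at least five~\cite{Pe} and for manifolds with an $\mathcal F$-structure~\cite{PP}. Product metrics show that $\Vs(F\times B)\leq\Vs(F)\Vs(B)$. In a twisted bundle the metric on the fiber has to vary, and one can make this variation slow only by enlarging the base, which costs volume. The loss can be unavoidable: a hyperbolic 3-manifold that fibers over the circle has $\Vs>0$, while $\Vs(S^1)=0$. This leads to the following problem.

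\begin{que}\label{q:main}
For which closed manifolds $F$ does every smooth bundle $F\to E\to B$ satisfy
\begin{equation}\label{eq:product}
\Vs(E)\leq\Vs(F)\cdot\Vs(B)\,?
\end{equation}
\end{que}

In the statements below, fiber, base and total space are closed, connected and oriented, and have positive dimension. We settle the question for all 3-dimensional fibers:

\begin{thm}\label{t:main}
Every smooth bundle $M\to E\to B$ with $\dim M=3$ satisfies
\[
\Vs(E)\leq\Vs(M)\cdot\Vs(B).
\]
\end{thm}

The bound does not depend on the bundle. Since $\Vs(M)=0$ exactly when the geometric decomposition of $M$ has no hyperbolic piece, we obtain:

\begin{cor}\label{c:sign}
Let $M\to E\to B$ be a bundle with $\dim M=3$. If $M$ has no hyperbolic piece, or if $\sigma(B)\geq0$, or if $B=S^1$, then $\sigma(E)\geq0$.
\end{cor}

Over the circle this determines the sign completely:

\begin{cor}\label{c:tori}
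Let $E$ be the mapping torus of an orientation-preserving diffeomorphism of a closed 3-manifold $M$. If $M$ has an aspherical prime summand, then $\sigma(E)=0$. Otherwise $\sigma(E)>0$.
\end{cor}

Lower bounds for $\Vs$ come from the simplicial volume $\|X\|$. Gromov conjectured that for each $n\geq3$ there is $c_n>0$ such that
\begin{equation}\label{eq:gromov}
\Vs(X)\geq c_n\|X\|
\end{equation}
for all closed oriented $n$-manifolds. A proof of the equivalent integral inequality appears in the recent preprint~\cite{OAI}; see also~\cite{MWXYZ}. We use (\ref{eq:gromov}) only to show that certain manifolds have $\Vs>0$, and none of the results above depends on it. For example, since $\|M\times B\|\geq\|M\|\|B\|$ by~\cite{Gr}, it shows that Theorem \ref{t:main} is optimal up to a universal factor when $\dim B\leq3$. It also supplies one direction in each of the next two statements.

\begin{cor}\label{c:four}
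The total space of a 4-dimensional fiber bundle has negative Yamabe invariant if and only if both fiber and base are surfaces of genus at least two.
\end{cor}

\begin{cor}\label{c:dimensions}
Inequality (\ref{eq:product}) holds for all bundles with $d$-dimensional fiber if and only if $d=1$ or $d=3$.
\end{cor}

\begin{rem}
Some cases of Corollary \ref{c:sign} were known. Fibers of positive scalar curvature are covered by a theorem of Bamler and Kleiner~\cite{BK1}, bundles with an $\mathcal F$-structure by~\cite{CG,PP}, and the Inoue and Kodaira surfaces by~\cite{PP,Al}. For mapping tori of arbitrary 3-manifolds, Bucher and Neofytidis~\cite{BN} proved that the simplicial volume vanishes, by separating the prime summands in a model of the classifying space. The same vanishing holds for the minimal volume entropy~\cite{BCMM}. These two homotopy invariants do not control $\Vs$ from above: both vanish on simply connected complex surfaces of general type, which have $\sigma<0$ by~\cite{LeB}.
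\end{rem}

To prove Theorem \ref{t:main} we must therefore separate the prime summands of the fiber by smooth operations on $E$. In general no system of reducing spheres is preserved by the monodromy, so we cannot cut $E$ along a subbundle. We construct a cobordism instead:

\begin{thm}\label{t:filling}
Let $M=P_1\#\cdots\#P_r\#(\#_mS^1\times S^2)$ be a closed oriented 3-manifold which is not prime, where $r\geq0$ and the $P_i\neq S^3$ are irreducible. Set $P=P_1\sqcup\dots\sqcup P_r$. For every bundle $M\to E\to B$ there is a smooth bundle $V\to Z\to B$ of compact 4-manifolds such that:
\begin{itemize}
\item[(1)] $V$ is built from a collar of $P$ by attaching $0$-handles and $1$-handles, and $\partial V=P\sqcup M$;
\item[(2)] the fiberwise boundary of $Z$ is $E'\sqcup E$, where $E'\to B$ is a bundle with fiber $P$.
\end{itemize}
\end{thm}

For $r=0$ and $B=S^1$ this is the extension theorem of Laudenbach and Po\'enaru~\cite{LP}. Describing $M$-bundles through $1$-handle attachments to $P$ was proposed by Hatcher~\cite{H4}. Boyd, Bregman and Steinebrunner~\cite{BBS2} carried this out on classifying spaces, and in particular associated a $P$-bundle to each $M$-bundle. Like them, we start from their theorem that the space of sphere systems is contractible~\cite{BBS1}. To obtain the smooth manifold $Z$, we put flat conformal structures on the simply connected pieces and fill them with regions of hyperbolic 4-space. Such fillings do not change when a sphere is added to the system. Flat conformal structures were also used in~\cite{BK1} to treat families of 3-manifolds of positive scalar curvature.

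\subsection*{Outline}
Section \ref{s:preliminary} recalls the properties of $\Vs$ that we need. Theorem \ref{t:filling} is proved in Section \ref{s:filling} and Theorem \ref{t:main} in Section \ref{s:main}. The remaining corollaries are deduced in Section \ref{s:corollaries}.

\section{Preliminary observations}\label{s:preliminary}

Write $t^-=\max\{-t,0\}$. The following standard lemma lets us ignore regions of small volume and bounded curvature.

\begin{lem}\label{l:integral}
If $X$ is closed and connected of dimension $n\geq3$, then
\[
\Vs(X)=\inf_g\int_X\bigl(\scal_g^-/n\bigr)^{n/2}d\vol_g=\bigl(\sigma(X)^-/n\bigr)^{n/2}.
\]
\end{lem}
\begin{proof}
The first quantity is clearly at least the second. By H\"older's inequality, the Yamabe constant of $[g]$ is at least $-\|\scal_g^-\|_{L^{n/2}}$, so the second is at least the third. Finally, there are unit volume metrics of constant scalar curvature arbitrarily close to $\sigma(X)$. Rescaling them shows that the third is at least the first.
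\end{proof}

We use two deeper facts. The first is due to Kobayashi for connected sums and to Petean and Yun in general; see also~\cite{ADH}.

\begin{thm}[\cite{Ko,PY}]\label{t:surgery}
Let $X$ be a closed, possibly disconnected manifold of dimension at least three. If $X'$ is obtained from $X$ by a surgery of codimension at least three, then $\Vs(X')\leq\Vs(X)$.
\end{thm}

The second is a consequence of Perelman's work; see~\cite{An} and~\cite[Section 93]{KL}. For a closed oriented 3-manifold $M$, let $v(M)$ be the total volume of the hyperbolic pieces of its prime summands, in curvature $-1$. Then
\begin{equation}\label{eq:perelman}
\Vs(M)=2^{3/2}\,v(M).
\end{equation}

Next, we recall the simplest collapsing construction of Cheeger and Gromov~\cite{CG}.

\begin{lem}\label{l:collapse}
Let $(X,g)$ be compact, possibly with boundary, and let $\mathcal V\subset TX$ be a subbundle of rank $k\geq1$ that locally has a frame of commuting Killing fields. Set $g_\varepsilon=\varepsilon^2g|_{\mathcal V}+g|_{\mathcal V^\perp}$ for $0<\varepsilon\leq1$. Then $\vol(g_\varepsilon)=\varepsilon^k\vol(g)$, and the curvature of $g_\varepsilon$ is bounded independently of $\varepsilon$. If $X$ is closed, then $\Vs(X)=0$.
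\end{lem}
\begin{proof}
In local coordinates $(y,\theta)$ in which the Killing fields are the $\partial/\partial\theta_j$, we have
\[
g_\varepsilon=g_0+\varepsilon^2h(d\theta+A,d\theta+A),
\]
where $g_0$, $h$ and the $\R^k$-valued $1$-form $A$ involve only $y$. Substituting $\theta'=\varepsilon\theta$ gives $g_0+h(d\theta'+\varepsilon A,d\theta'+\varepsilon A)$. This is a smooth family of metrics for $\varepsilon\in[0,1]$, with coefficients independent of $\theta'$.
\end{proof}

Finally, we will use standard facts on families without further comment. A bundle with weakly contractible fiber over a manifold has a section, and partial sections extend. A structure group can be reduced along a weak equivalence. Continuous families of embeddings, submanifolds or diffeomorphisms can be approximated by smooth ones, relative to a closed set near which they are already smooth.

\section{Proof of Theorem \ref{t:filling}}\label{s:filling}

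Throughout this section $M$ is not prime. We first find sphere systems locally over $B$. We then fill a single fiber in a way that is insensitive to enlarging the system, and finally make the required choices in families.

\subsection{Sphere systems}

Let $\Sigma\subset M$ be a finite union of disjoint embedded 2-spheres. The components of $M$ cut open along $\Sigma$ are its \emph{pieces}. We call $\Sigma$ a \emph{sphere system} if every piece becomes irreducible when its boundary is capped with balls. A piece is \emph{trivial} if it becomes $S^3$, and \emph{prime} otherwise. The capped prime pieces are $P_1,\dots,P_r$. Since $M$ is reducible, every piece has non-empty boundary.

Consider the sphere systems in which no sphere bounds a ball and no two spheres are parallel. They form a poset under inclusion, topologized as a space of submanifolds. The following holds for every closed connected oriented $M\neq S^1\times S^2$; see also~\cite[Section 2.2]{BBS2}.

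\begin{thm}[\cite{BBS1}]\label{t:BBS}
The geometric realization of the nerve of this topological poset is contractible.
\end{thm}

\begin{lem}\label{l:systems}
There are a finite open cover $\{U_k\}$ of $B$, indexed by integers, and smooth subbundles $\Sigma_k\subset E|_{U_k}$ whose fibers are sphere systems, such that $\Sigma_k\subset\Sigma_l$ over $U_k\cap U_l$ whenever $k<l$.
\end{lem}
\begin{proof}
The group $\Diff^+(M)$ acts on the realization in Theorem \ref{t:BBS}, and the associated bundle over $B$ has a section. Its value at $x$ is a formal convex combination of nested sphere systems in $E_x$. Let $U_k$ be the open set on which a system with exactly $k$ spheres has positive weight, and let $\Sigma_k(x)$ be that system. These are continuous nested families. Pass to a finite subcover and shrink it, so that each family is defined on the closure of its $U_k$. Distinct spheres in a common fiber are then a uniform distance apart.

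The pairs $(x,S)$, with $S$ a component of $\Sigma_k(x)$, form a finite cover of $U_k$. The inclusions $\Sigma_k\subset\Sigma_l$ glue these covers to a manifold $\mathcal S$ with a local diffeomorphism to $B$. It is Hausdorff, because any two points over $x$ lie in the cover with the largest index occurring at $x$. Now approximate the family of spheres parametrized by $\mathcal S$ by a smooth one. A close approximation preserves disjointness and the isotopy classes of the systems, and the nesting is preserved by construction.
\end{proof}

\subsection{Filling one fiber}

We use two classical theorems. By Liouville's theorem, a conformal map between connected open subsets of $S^3$ is the restriction of a unique M\"obius transformation. By Kuiper's theorem~\cite{Ku}, a closed simply connected conformally flat 3-manifold is conformally diffeomorphic to $S^3$.

Let $\Sigma$ be a sphere system. A \emph{round structure} for $\Sigma$ is a germ of a flat conformal structure along the union of $\Sigma$ and the trivial pieces, such that each sphere $S\subset\Sigma$ has a neighborhood with a conformal embedding into $S^3$ taking $S$ to a round sphere. The germ of this embedding is unique up to a M\"obius transformation. We can therefore close up each piece $N$ canonically by round balls, which we call \emph{caps}. Denote the resulting closed manifold by $\widehat N$. If $N$ is trivial, then $\widehat N$ is conformally $S^3$ and its caps are round balls in $S^3$. Let $P(\Sigma)$ be the disjoint union of the capped prime pieces.

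Let $\BB$ be the closed unit 4-ball, viewed as the compactification of hyperbolic space. M\"obius transformations of $S^3$ extend uniquely to $\BB$, so for trivial $N$ the sphere $\widehat N$ bounds a canonical ball $\BB(\widehat N)$. A round 2-sphere spans a totally geodesic 3-disk in $\BB$, its \emph{wall}. Disjoint round spheres have disjoint walls. For a round ball $C\subset S^3$, let $H(C)\subset\BB$ be the closed half-ball between $C$ and the wall of $\partial C$.

A \emph{filling datum} for $\Sigma$ consists of a round structure and, for each cap $C\subset P(\Sigma)$, a germ of an embedding
\[
e_C\colon(\text{neighborhood of }H(C)\text{ in }\BB)\longrightarrow P(\Sigma)\times[0,\infty).
\]
We require that $e_C$ restricts on $S^3$ to the conformal identification with a neighborhood of the cap in $P(\Sigma)\times\{0\}$, and that the sets $e_C(H(C))$ are pairwise disjoint.

Given such a datum, start with
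\[
P(\Sigma)\times[0,\infty)\ \sqcup\bigsqcup_{N\text{ trivial}}\BB(\widehat N)
\]
and remove the half-ball over every cap, keeping its wall. Call the remaining components \emph{blocks}. Each sphere $S\subset\Sigma$ gives rise to two caps. A conformal chart near $S$ identifies them with complementary round balls in $S^3$. It therefore identifies the neighborhoods of the two corresponding walls in the blocks with the two sides of a single wall in $\BB$. Glue the two walls accordingly, and use a neighborhood of that wall in $\BB$ as a chart. By Liouville's theorem, the result does not depend on the conformal chart.

We obtain a smooth 4-manifold $V(\Sigma)$ with boundary $M$, which contains $P(\Sigma)\times[R,\infty)$ for large $R$. Truncate it at height $R$. After rounding corners, each truncated block is a copy of $P_i\times[0,R]$ or of $D^4$, and gluing two walls amounts to attaching a $1$-handle. Thus the truncated manifold satisfies condition (1) of Theorem \ref{t:filling}.

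\begin{lem}\label{l:restrict}
Let $\Sigma\subset\Sigma'$ be sphere systems. A filling datum for $\Sigma'$ induces a filling datum for $\Sigma$, a diffeomorphism $P(\Sigma')\cong P(\Sigma)$, and a diffeomorphism $V(\Sigma')\cong V(\Sigma)$. The latter is the identity on $M$, and on the ends it is the product of the former with the identity. For $\Sigma\subset\Sigma'\subset\Sigma''$, all three constructions are transitive.
\end{lem}
\begin{proof}
A trivial piece for $\Sigma$ is a union of trivial pieces for $\Sigma'$, so the round structure restricts.

Let $N$ be a prime piece for $\Sigma$. Since $\widehat N$ is irreducible and is not $S^3$, every sphere of $\Sigma'$ in the interior of $N$ bounds a unique ball in $\widehat N$. Among these balls and the caps of $N$, any two are nested or disjoint, for otherwise they would cover $\widehat N$ and force $\widehat N=S^3$. Let $D_1,\dots,D_q$ be the maximal ones. The closure $N'$ of their complement is the only prime piece for $\Sigma'$ in $N$.

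Each $D_j$ is a union of caps of $N$ and trivial pieces for $\Sigma'$, so it is conformally flat. Capping it off from the outside and applying Kuiper's theorem shows that it is a round ball. Hence the identity of $N'$ extends uniquely to a diffeomorphism $\widehat{N'}\to\widehat N$ that takes the caps of $N'$ conformally to the $D_j$. This defines $P(\Sigma')\cong P(\Sigma)$. Every cap $C$ of $N$ is a round ball in some $D_j$. Thus $H(C)\subset H(D_j)$, and we define $e_C$ by restricting $e_{D_j}$.

Now consider the spheres of $\Sigma'\setminus\Sigma$. Those in a trivial piece $N$ are round in $\widehat N$, and span walls in $\BB(\widehat N)$. Those in a prime piece are round in some $D_j$, and span walls in $e_{D_j}(H(D_j))$. Cut the blocks of $V(\Sigma)$ along all these walls. The unbounded components are exactly the unbounded blocks of $V(\Sigma')$. Every other component is the region of $\BB$ bounded by a trivial piece for $\Sigma'$ and the walls of its boundary spheres. It is identified with the corresponding block of $V(\Sigma')$ by the unique M\"obius map that is the identity on that piece. These identifications respect the charts along the walls, so they give $V(\Sigma')\cong V(\Sigma)$.

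Transitivity follows from the uniqueness of all the conformal extensions involved.
\end{proof}

\subsection{Filling in families}

A family of filling data is \emph{smooth} if, locally in the parameter, the germs have representatives on fixed neighborhoods that vary smoothly. Developing maps can be chosen to vary smoothly with the conformal structure, since they are obtained by solving ordinary differential equations along paths. Thus $P(\Sigma)$ and $V(\Sigma)$ form smooth bundles over the parameter space, and the identifications of Lemma \ref{l:restrict} are smooth bundle isomorphisms.

\begin{lem}\label{l:extend}
Let $U\subset B$ be open, let $\Sigma\subset E|_U$ be a smooth family of sphere systems, and let $A\subset K\subset U$ be compact. Every smooth family of filling data defined near $A$ agrees near $A$ with a smooth family defined near $K$.
\end{lem}
\begin{proof}
We extend over one handle of the base at a time. We may thus assume that the parameter space is $D=D^p\times D^q$, that the pair $(M,\Sigma)$ is constant, and that the family is given near $D_0=\partial D^p\times D^q$.

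\medskip

{\em Step 1. The spheres.} Let $S\subset\Sigma$ be an oriented sphere. The induced conformal structures on $S$ extend over $D$, because Riemannian metrics form a convex set. By uniformization with parameters~\cite{EE}, there is a smooth family of orientation-preserving conformal diffeomorphisms $u_x\colon S^2\to S$, $x\in D$. Regard $S^2$ as the equator of $S^3$. Every conformal automorphism of the equator extends to $S^3$. So, for $x$ near $D_0$, the map $u_x$ extends uniquely to an orientation-preserving conformal embedding of a thin neighborhood of the equator.

The space of tubular neighborhoods with prescribed restriction to $S$ and prescribed coorientation is contractible. Hence, after making the neighborhood thinner, we can extend this family of embeddings over $D$, still restricting to $u_x$. Pushing forward the standard conformal structure defines the round structure near $\Sigma$ for all $x\in D$.

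The capped pieces now form bundles over $D$ with parametrized caps. Enlarge each cap slightly and uniformly within its conformal chart. We trivialize these bundles so that the parametrized enlarged caps are constant.

\medskip

{\em Step 2. The trivial pieces.} Let $N$ be trivial, with enlarged caps $C_0,\dots,C_k$. Fix an orientation-preserving conformal embedding $\varphi_0\colon C_0\to S^3$. By Hatcher's proof of the Smale conjecture~\cite{H2}, the space $\mathcal D$ of diffeomorphisms $\widehat N\to S^3$ extending $\varphi_0$ is contractible. By the theorems of Kuiper and Liouville, the flat conformal structures on $\widehat N$ that are standard on all the $C_j$ correspond bijectively to the subspace $\mathcal D'\subset\mathcal D$ of maps that are conformal on $C_1,\dots,C_k$.

By isotopy extension, restriction is a fibration
\[
\mathcal D\longrightarrow\operatorname{Emb}^+\bigl(C_1\sqcup\dots\sqcup C_k,\ S^3\setminus\varphi_0(C_0)\bigr),
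\]
and $\mathcal D'$ is the preimage of the subspace of conformal embeddings. The inclusion of this subspace is a weak equivalence. Indeed, shrinking the balls to their centers shows that both spaces are weakly equivalent to the space of positively framed configurations of $k$ points. Hence $\mathcal D'\to\mathcal D$ is a weak equivalence, and $\mathcal D'$ is weakly contractible. The family of conformal structures on $N$ therefore extends over $D$, and the extension agrees with that of Step 1 near $\partial N$.

\medskip

{\em Step 3. The half-balls.} For an enlarged cap $C\subset P(\Sigma)$, use upper half-space coordinates
\[
H(C)=\{(y,t)\in\R^3\times[0,\infty)\mid |y|^2+t^2\leq1\}.
\]
Write $e_C=(e_1,e_2)$, so that $e_1(y,0)=y$, $e_2(y,0)=0$ and $\partial_te_2(y,0)>0$. The embeddings
\[
e_C^\lambda(y,t)=\bigl(e_1(y,\lambda t),\ \lambda^{-1}e_2(y,\lambda t)\bigr),\qquad 0<\lambda\leq1,
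\]
extend smoothly to $\lambda=0$, with $e_C^0(y,t)=(y,t\,\partial_te_2(y,0))$. For every $\lambda\in[0,1]$, different caps give disjoint images. This deforms the space of choices onto the convex set of maps $(y,t)\mapsto(y,a(y)t)$ with $a>0$. The space of choices is thus contractible, and the family extends over $D$.
\end{proof}

We can now construct $Z$. Take $U_k$ and $\Sigma_k$ from Lemma \ref{l:systems}, and compact sets $K_k\subset U_k$ whose interiors cover $B$. In decreasing order of $k$, we choose smooth filling data for $\Sigma_k$ near $K_k$ such that, for every $l>k$, they are induced by the data for $\Sigma_l$ near $K_k\cap K_l$. This is possible: by transitivity, the data already chosen induce a single family near $K_k\cap\bigcup_{l>k}K_l$, and Lemma \ref{l:extend} extends it.

By Lemma \ref{l:restrict}, the bundles $P(\Sigma_k)$ over the interiors of the $K_k$ glue to a bundle $E'\to B$. Likewise, the bundles $V(\Sigma_k)$ glue to a bundle with fiberwise boundary $E$. By compactness, the latter contains $E'\times[R,\infty)$ for some $R$. Removing $E'\times(R,\infty)$ gives $Z$, and Theorem \ref{t:filling} is proved.

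\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $b=\dim B$ and $n=b+3$. In view of (\ref{eq:perelman}), we have to show that
\begin{equation}\label{eq:goal}
\Vs(E)\leq2^{3/2}\,v(M)\Vs(B).
\end{equation}

\subsection{Bundles with non-prime fibers}

Let $Z$ be given by Theorem \ref{t:filling}, and choose a handle decomposition of $B$. Build $Z$ from a collar of $E'$ by adding the part over one handle of $B$ at a time. Over a $j$-handle this part is $D^j\times D^{b-j}\times V$, and it meets the previous stage in
\[
(\partial D^j\times D^{b-j}\times V)\ \cup\ (D^j\times D^{b-j}\times\text{collar of }P).
\]
Each $i$-handle of $V$ thus contributes one handle of index $i+j$. Since $i\leq1$, the cobordism $Z$ is built on $E'$ with handles of index at most $b+1=n-2$.

A $0$-handle adds a component $S^n$, which has $\Vs=0$. A handle of index $1\leq\lambda\leq n-2$ performs a surgery of codimension $n-\lambda+1\geq3$. Theorem \ref{t:surgery} gives
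\[
\Vs(E)\leq\Vs(E').
\]

Each component $E'_c$ of $E'$ is a bundle with connected prime fiber $Q_c$ over a connected cover $B_c\to B$ of some finite degree $d_c$. Counting the components of $P$ gives $\sum_cd_c\,v(Q_c)=v(M)$, and lifting metrics gives $\Vs(B_c)\leq d_c\Vs(B)$. It is therefore enough to prove (\ref{eq:goal}) for prime fibers.

\subsection{Bundles with prime fibers}

From now on $M$ is prime. Fix $\delta>0$ and a metric $g_B$ on $B$ with
\begin{equation}\label{eq:base}
\scal_{g_B}\geq-2b,\qquad\vol(B,g_B)\leq2^{-b/2}(\Vs(B)+\delta).
\end{equation}
We also write $g_B$ for its pullbacks. By geometrization, one of the following cases occurs.

\subsubsection*{Fibers of positive scalar curvature}
Suppose that $\pi_1(M)$ is finite or $M=S^1\times S^2$. Bamler and Kleiner~\cite{BK1} proved that the space of metrics of positive scalar curvature on a closed orientable 3-manifold is empty or contractible. So $E$ has a smooth fiberwise metric of positive scalar curvature. Choose a horizontal distribution and scale the fibers by a small factor $\varepsilon$. The scalar curvature of the resulting submersion metric is $\varepsilon^{-2}\scal_{\mathrm{fiber}}+O(1)$. Hence $\sigma(E)>0$ and $\Vs(E)=0$.

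\subsubsection*{Hyperbolic fibers}
Let $N$ be a closed hyperbolic 3-manifold, or a finite volume one truncated along horospherical tori of equal small area. The inclusion of the finite group $\Isom(N)$ into $\Diff(N)$ is a weak equivalence. This is due to Gabai~\cite{Ga} in the closed case, and follows from Mostow--Prasad rigidity and~\cite{Wa,H1,Iv} in the cusped case. Every $N$-bundle over a finite cover of $B$ therefore carries a metric that is locally the product of $g_B$ and the hyperbolic metric. Its scalar curvature is at least $-2b-6=-2n$.

For $M=N$, we obtain from (\ref{eq:base}) that
\begin{equation}\label{eq:hyperbolic}
\int(\scal^-/n)^{n/2}\,d\vol\leq2^{n/2}\,v(M)\vol(B,g_B)\leq2^{3/2}\,v(M)(\Vs(B)+\delta).
\end{equation}
Lemma \ref{l:integral} yields (\ref{eq:goal}) as $\delta\to0$.

\subsubsection*{Flat fibers and Anosov torus bundles}
Here $M=\pi\backslash G$, where $G=\R^3$ or $G=Sol^3$, and $\pi\subset G\rtimes\operatorname{Aut}(G)$. Let $G_0$ be the nilradical of $G$, which is $\R^3$ or $\R^2$ respectively. Left translations by $G_0$ define a local action on $M$, normalized by the Lie group $\Aff(M)$ of affine diffeomorphisms.

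By Bieberbach's theorem and its analogue for completely solvable groups~\cite{LR}, we have $\pi_0\Aff(M)=\operatorname{Out}(\pi)$. The identity component of $\Aff(M)$ is a torus of translations from $G_0$, with fundamental group the center of $\pi$. Since $M$ is Haken, $\Diff(M)$ has the same homotopy groups~\cite{Wa,H1,Iv}, and $\Aff(M)\to\Diff(M)$ is a weak equivalence.

Reduce the structure group to $\Aff(M)$ and choose a connection. By a partition of unity on $B$, choose fiber metrics invariant under the local $G_0$-action. Since $G_0$ is abelian, its local action also preserves the horizontal distribution, and hence the submersion metric on $E$. Lemma \ref{l:collapse} gives $\Vs(E)=0$.

\subsubsection*{Other Seifert fibers}
We allow boundary here, for use in the last case.

\begin{lem}\label{l:seifert}
Let $N$ be a compact orientable aspherical Seifert manifold with empty or incompressible boundary. Assume that $N$ is neither $T^2\times I$ nor a closed flat manifold. Then every smooth $N$-bundle carries a nowhere zero vertical vector field $\xi$, defined up to sign and tangent to the boundary, which locally generates a circle action.
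\end{lem}
\begin{proof}
We first reduce the structure group to the diffeomorphisms preserving a Seifert fibration. Suppose $N$ is Haken. By the uniqueness of Seifert fibrations~\cite{Wa0}, the image of a fixed fibration under any diffeomorphism is isotopic to it. (The twisted $I$-bundle over the Klein bottle has two fibrations, but they are not diffeomorphic.) Moreover, each component of the space of Seifert fibrations of $N$ is contractible~\cite[Section 3.9]{HKMR}. This gives the reduction. If $N$ is not Haken, then $\Isom(N)\to\Diff(N)$ is a weak equivalence for a suitable geometric metric, by~\cite{MS} for $\mathbb H^2\times\R$ and $\widetilde{SL_2}$, and by~\cite{BK2} for $Nil^3$. In these geometries, isometries preserve the fibration.

Now choose any fiberwise metric. Near a Seifert fiber, pass to a finite cover on which the family of fibrations is a trivial circle bundle. There, multiply the unit tangent field of each circle by the length of that circle. The resulting field is smooth and its flow has period one. It descends, and the local definitions agree up to sign because they do so on regular fibers.
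\end{proof}

If $M=N$ is closed, average a metric on $E$ over the local circle actions. Lemma \ref{l:collapse} again gives $\Vs(E)=0$.

\subsubsection*{Non-trivial JSJ-decomposition}
In the remaining case, $M$ is not a torus bundle and has a non-empty JSJ system of tori. Its pieces are hyperbolic or as in Lemma \ref{l:seifert}.

The space of submanifolds isotopic to the JSJ system is weakly contractible. To see this, recall Hatcher's theorem~\cite{H1,H3}: if $T$ is an incompressible torus in a compact orientable irreducible 3-manifold $N$, and $T$ is not a fiber of a fibration over the circle, then $\Diff(T)\to\operatorname{Emb}(T,N)$ is an isomorphism on $\pi_i$ for $i\geq1$. Apply it to one torus at a time. It remains to check that a diffeomorphism isotopic to the identity and preserving the system preserves each torus and acts trivially on its fundamental group. Such a diffeomorphism has a lift commuting with $\pi_1(M)$. This lift acts trivially on the minimal Bass--Serre tree, since $\pi_1(M)$ does not act on that tree as translations of a line. The claim follows.

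Since diffeomorphisms preserve the JSJ system up to isotopy, $E$ contains a subbundle $\mathcal T$ of JSJ tori. We divide $E$ into a fiberwise tubular neighborhood of $\mathcal T$ and bundles of hyperbolic or Seifert pieces over finite covers of $B$. Each boundary component of these parts is a torus bundle over a finite cover of $B$.

The inclusion $T^2\rtimes\mathrm{GL}_2(\Z)\to\Diff(T^2)$ is a weak equivalence~\cite{EE}. So every torus bundle has a fiberwise affine structure with this structure group, unique up to fiberwise isotopy. Given such a structure, a connection and a flat metric $h$ on each fiber define the metrics
\begin{equation}\label{eq:standard}
g_B+\varepsilon^2h(\eta,\eta),\qquad\eta=d\theta+A.
\end{equation}
Here $\theta$ denotes local affine fiber coordinates, and $h$ and $A$ depend only on the base. Let $\varepsilon$ be small and $L=\log(1/\varepsilon)$. On each part we construct a metric which, near each boundary component, is the product of $ds^2$ and a metric (\ref{eq:standard}) with $h$ and $A$ independent of $\varepsilon$.

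\medskip

{\em The neighborhood of $\mathcal T$.} Choose a metric (\ref{eq:standard}) on $\mathcal T$, and take the local product with a unit interval. The curvature is bounded by Lemma \ref{l:collapse}, and the volume is $O(\varepsilon^2)$.

\medskip

{\em The hyperbolic pieces.} Use the local product metric constructed above. Extend it along each cusp, for $0\leq s\leq L+1$, by
\[
ds^2+g_B+\varepsilon^2\phi(s-L)^2\,h(d\theta,d\theta).
\]
Here $h$ is the horospherical metric, and $\phi$ is a fixed positive smooth function with $\phi(u)=e^{-u}$ for $u\leq-1$ and $\phi(u)=1$ for $u\geq0$. Up to $s=L-1$, this is the local product with the complete hyperbolic metric. The total contribution of these regions to $\int(\scal^-/n)^{n/2}$ is therefore bounded as in (\ref{eq:hyperbolic}). The regions $L-1\leq s\leq L+1$ have bounded curvature and volume $O(\varepsilon^2)$.

\medskip

{\em The Seifert pieces.} Let $\xi$ be as in Lemma \ref{l:seifert}. Choose a $\xi$-invariant fiberwise metric on the boundary tori, and replace it by the conformal flat metric of area one. This metric is still invariant, so it defines an affine structure in which $\xi$ is a translation. Using an equivariant collar, choose a $\xi$-invariant metric on the whole part that equals $ds^2+g_B+h(\eta,\eta)$ near the boundary. Scale it by $\varepsilon$ in the direction of $\xi$. By Lemma \ref{l:collapse}, the curvature stays bounded and the volume is $O(\varepsilon)$.

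In local affine coordinates on the boundary with $\xi=\pm\partial/\partial\theta_1$, write
\[
h(\eta,\eta)=\alpha^2+\beta^2,\qquad\alpha=a_1(\eta_1+c\,\eta_2),\qquad\beta=a_2\eta_2,
\]
where $a_1,a_2>0$ and $c$ are functions on the base. The forms $\alpha^2$ and $\beta^2$ are globally defined, being the components along $\xi$ and orthogonal to it. Attach a collar $0\leq s\leq L+1$ with the metric
\[
ds^2+g_B+\varepsilon^2\alpha^2+f(s)^2\beta^2.
\]
We take $f$ with values in $[\varepsilon,1]$, equal to $1$ near $0$ and to $\varepsilon$ near $L+1$, and such that the first two derivatives of $\log f$ are bounded independently of $\varepsilon$. The collar ends in the form (\ref{eq:standard}) and has volume $O(\varepsilon L)$.

To bound its curvature at $s=s_0$, put $f_0=f(s_0)$, $\theta_1'=\varepsilon\theta_1$ and $\theta_2'=f_0\theta_2$. With $\eta_1'=d\theta_1'+\varepsilon A_1$ and $\eta_2'=d\theta_2'+f_0A_2$, we have
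\[
\varepsilon\alpha=a_1\Bigl(\eta_1'+\frac{\varepsilon}{f_0}\,c\,\eta_2'\Bigr),\qquad f\beta=\frac{f}{f_0}\,a_2\eta_2'.
\]
Since $\varepsilon\leq f_0\leq1$, the metric coefficients in these coordinates are uniformly positive definite and uniformly bounded in $C^2$ near $s_0$. The curvature is thus bounded independently of $\varepsilon$ and $s_0$.

\medskip

It remains to join the parts. After a fiberwise isotopy, which does not change $E$, each gluing map is fiberwise affine. Insert a collar of length one, and on it interpolate between the two pairs $(h,A)$ by a path that is independent of $\varepsilon$ and constant near its ends. By Lemma \ref{l:collapse}, these collars have bounded curvature and volume $O(\varepsilon^2)$.

We have constructed smooth metrics $g_\varepsilon$ on $E$ with
\[
\int_E\bigl(\scal_{g_\varepsilon}^-/n\bigr)^{n/2}d\vol_{g_\varepsilon}\leq2^{3/2}\,v(M)(\Vs(B)+\delta)+O\bigl(\varepsilon\log(1/\varepsilon)\bigr).
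\]
Let first $\varepsilon$ and then $\delta$ tend to zero. Lemma \ref{l:integral} gives (\ref{eq:goal}), which proves Theorem \ref{t:main}.

\section{Proofs of Corollaries}\label{s:corollaries}

Corollary \ref{c:sign} is immediate from (\ref{eq:goal}) and Lemma \ref{l:integral}.

\subsection{Mapping tori}

\begin{proof}[Proof of Corollary \ref{c:tori}]
If $M$ has no aspherical summand, then it is a connected sum of spherical space forms and copies of $S^1\times S^2$, and so has a metric of positive scalar curvature~\cite{GL}. Our argument for such fibers did not use primeness, and it gives $\sigma(E)>0$.

If $M$ has an aspherical summand, then it has no metric of positive scalar curvature. By~\cite{CRZ}, the product of such a closed orientable 3-manifold with $\R$ has no complete metric of positive scalar curvature. Since $M\times\R$ covers $E$, we get $\sigma(E)\leq0$. Corollary \ref{c:sign} gives equality.
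\end{proof}

\subsection{Four-dimensional bundles}

\begin{proof}[Proof of Corollary \ref{c:four}]
If the fiber is $S^1$ or $T^2$, the structure group reduces to the affine group, and $\Vs(E)=0$ by Lemma \ref{l:collapse}. If the fiber is $S^2$, the structure group reduces to $\mathrm{SO}(3)$, and $E$ has positive scalar curvature. A bundle over $S^2$ with fiber of genus at least two is trivial~\cite{EE}, so it also has positive scalar curvature. If the base is $S^1$ or $T^2$, then $E$ fibers over the circle with 3-dimensional fiber, and Corollary \ref{c:sign} applies. In the only case left, fiber and base have genus at least two. Then $\|E\|>0$ by~\cite{HK}, and $\sigma(E)<0$ by (\ref{eq:gromov}).
\end{proof}

\subsection{Fibers of other dimensions}

\begin{proof}[Proof of Corollary \ref{c:dimensions}]
For $d=1$ use Lemma \ref{l:collapse}, and for $d=3$ use Theorem \ref{t:main}. In the other dimensions we take the examples of~\cite{BN}. Let $N$ be a closed hyperbolic 3-manifold fibering over the circle. By (\ref{eq:perelman}), it violates (\ref{eq:product}) with $d=2$. For $d\geq4$, let $N'$ be a closed oriented hyperbolic manifold of dimension $d-2$. Then $N\times N'$ fibers over the circle with $d$-dimensional fiber and has positive simplicial volume~\cite{Gr}. So $\Vs(N\times N')>0$ by (\ref{eq:gromov}), whereas the right-hand side of (\ref{eq:product}) is zero.
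\end{proof}

\begin{rem}
For 4-dimensional fibers, even positive scalar curvature of the fiber does not force $\sigma(E)\geq0$; compare~\cite{KR}. Let $X$ be the product of a closed oriented hyperbolic 3-manifold and a closed oriented hyperbolic surface. It is a contact manifold~\cite{Bo}, so it has an open book whose page $W$ has only handles of index at most two~\cite{Gi}. The double of $W$ is the boundary of $W\times I$, and thus has positive scalar curvature~\cite{GL}.

Extend the monodromy to the double by the identity, and let $E$ be the mapping torus. It is the union of the mapping torus of $W$ and $W\times S^1$. Include the first part in $X$. In the second, send a collar of the boundary onto the neighborhood $\partial W\times D^2$ of the binding, and project the rest to a page. This map $E\to X$ has degree one. Hence $\|E\|>0$, and $\sigma(E)<0$ by (\ref{eq:gromov}).
\end{rem}

\end{document}
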